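\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\operatorname{li}}
\newcommand{\Cor}{\operatorname{Cor}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title[Critical regularity for exponential mixing]
{The critical regularity for exponential mixing of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much smoothness is needed for exponential mixing to be typical among Anosov flows. For time changes of the suspension of an irreducible hyperbolic toral automorphism, we find the exact threshold $r_*\in(1,2]$ in terms of the eigenvalues. If $r>r_*$, every mixing time change of class $C^r$ mixes exponentially. If $r<r_*$, a generic one is mixing, but not exponentially. On the two-torus $r_*=2$. The second half holds for every smooth transitive Anosov flow, with $r_*$ given by its bunching exponent, and it also rules out a power saving in the prime orbit theorem. The proofs use a random superposition of wave packets below the threshold and Weyl differencing above it.
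\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is generally expected that a typical uniformly hyperbolic flow forgets its initial state exponentially fast. For a flow $\varphi^t$ preserving a probability measure $m$, this is measured by the correlations
$$
\Cor_t(f,g):=\int (f\circ\varphi^t)\,\bar g\,dm-\int f\,dm\int\bar g\,dm.
$$
The flow is called \emph{exponentially mixing} if $\Cor_t(f,g)$ decays exponentially for all H\"older $f$ and $g$. The question goes back to Bowen and Ruelle \cite{BR75}. It is delicate because nothing is stretched along the orbits, and indeed mixing Axiom A flows may mix slowly \cite{Ru83,Po85}. For Anosov flows, the Bowen--Ruelle conjecture predicts that mixing implies exponential mixing. A second prediction, due to Dolgopyat \cite{D98b}, is that exponential mixing holds on a $C^r$-open and dense set of hyperbolic flows; see \cite{BW20} for a discussion of both.

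One group of positive results relies on extra structure. Dolgopyat \cite{D98a} treated flows whose strong foliations are $C^1$ and not jointly integrable. Later it was shown that $C^{1+\eps}$ regularity of one foliation suffices for the SRB measure \cite{ABV16,AM16,BW20,MV23}. Contact flows were treated in \cite{L04,St25}. In the one-foliation results the flow itself need only be $C^{1+\eps}$, so its smoothness seems to play no role.

A second group relies on the smoothness of the flow instead. Tsujii \cite{T18} found a $C^3$-open and dense set of exponentially mixing volume-preserving Anosov flows in dimension three. Tsujii and Zhang \cite{TZ23} proved the Bowen--Ruelle conjecture in dimension three for $C^\infty$ flows, or for $C^r$ flows with $r$ large in terms of the expansion rates. Smooth time changes of some homogeneous flows are treated in \cite{KMNW,Hom26}. These works do not tell whether the smoothness is really needed, which leads to the following question.

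\smallskip
\emph{For which $r$ is exponential mixing typical among Anosov flows of class $C^r$?}
\smallskip

We show that there is a genuine threshold, and we locate it exactly for the basic algebraic family. Let $A\in GL_d(\Z)$ be hyperbolic, and let $X_A=\partial_t$ be the suspension vector field on
$$
M_A=\T^d\times[0,1]/(z,1)\sim(Az,0).
$$
Denote by $\lambda_-\le\lambda_+<1<\mu_-\le\mu_+$ the extreme moduli of the contracting and of the expanding eigenvalues, and set
\begin{equation}\label{1.theta}
\theta(A):=\min\left\{\frac{\log\mu_-}{|\log\lambda_-|},\ \frac{|\log\lambda_+|}{\log\mu_+}\right\}\in(0,1].
\end{equation}
A \emph{time change} of a vector field $X$ is a field $\rho X$ with $\rho>0$. If $X$ preserves $m$, then $\rho X$ preserves the normalized measure $m_\rho$ proportional to $\rho^{-1}m$. We write $c^r$ for the closure of $C^\infty$ in the $C^r$-norm. This is the separable H\"older space; it contains $C^{r'}$ for all $r'>r$, and $c^1=C^1$. A property is \emph{generic} if it holds on a residual set.

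Our main result is the following.

\begin{theorem}\label{Th.main}
Let the characteristic polynomial of $A$ be irreducible over $\mathbb Q$, let $m$ be the volume on $M_A$, and put $r_*:=1+\theta(A)$.
\par
1) Let $r>r_*$ and let $\rho\in C^r(M_A)$ be positive. If $\rho X_A$ is mixing with respect to $m_\rho$, then it is exponentially mixing. Such $\rho$ form an open and dense set.
\par
2) Let $1\le r<r_*$. For a generic positive $\rho\in c^r(M_A)$, the flow of $\rho X_A$ is mixing with respect to $m_\rho$, but not exponentially mixing.
\end{theorem}

The second part needs no algebraic structure. Every Anosov field $X$ has a bunching exponent $\theta(X)\in(0,1]$, see Definition \ref{Def.theta}, and $\theta(X_A)=\theta(A)$. Put
$$
N_k(t):=\sup\{|\Cor_t(f,g)|:\ \|f\|_{C^k}\le1,\ \|g\|_{C^k}\le1\}.
$$
Let $\pi(T)$ be the number of primitive closed orbits of period at most $T$, and let $h$ be the topological entropy.

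\begin{theorem}\label{Th.neg}
Let $X$ be a transitive $C^\infty$ Anosov field on a closed manifold $M$, let $m$ be any invariant probability measure, and let $1\le r<1+\theta(X)$. There is $p>0$ such that, for a generic positive $\rho\in c^r(M)$, the flow of $\rho X$ is topologically mixing and has the following properties.
\par
1) With respect to $m_\rho$, we have $\limsup_{t\to\infty}t^{pk}N_k(t)=\infty$ for every $k\ge1$. Moreover, some pair of $C^\infty$ observables has correlations that do not decay exponentially.
\par
2) $\limsup_{T\to\infty}T^pe^{-hT}\,|\pi(T)-\li(e^{hT})|=\infty$.
\end{theorem}

The second assertion should be compared with the exponentially small relative errors in \cite{PS98,TZ23} and the polynomial ones in \cite{PS01}. The same proof applies when the whole vector field is allowed to vary.

\begin{corollary}\label{Cor.fields}
Let $1\le r<2$, and let $\mathcal A^r$ be the open set of transitive Anosov fields $X\in c^r$ with $\theta(X)>r-1$. For a generic $X\in\mathcal A^r$, the estimate $\pi(T)=\li(e^{hT})+O(e^{h'T})$ fails for every $h'<h$. If $r>1$, the SRB measure of a generic $X\in\mathcal A^r$ is not exponentially mixing.
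\end{corollary}

Every smooth transitive Anosov field lies in $\mathcal A^r$ when $r$ is close to $1$. Thus, in these spaces, exponential mixing is not open and dense but meagre.

The exponent $1+\theta$ comes from one scaling law. The invariant form $\alpha$ with $\alpha(X)=1$ is $\theta$-H\"older, so on a tube of width $\delta$ it is the differential of a function up to an error $\delta^{1+\theta}$ in the values. A $C^r$-small perturbation at this scale has size $o(\delta^r)$. If $r<1+\theta$, the perturbation can absorb the error and create an approximate eigenfunction of frequency $b=\delta^{-1-\theta}$. If $r>1+\theta$, it cannot, and the error forces cancellations.

Several ingredients are borrowed. Approximate eigenfunctions were identified as the obstruction to fast mixing in \cite{D98b}. Wave packets of width $b^{-1/(1+\theta)}$ adapted to $\alpha$ are used by Faure and Tsujii \cite{FT23}. The function $K$ in \S\ref{s5} is a second difference of a template in the sense of \cite{T18,TZ23}, and polynomial non-concentration estimates based on templates occur in Leclerc's work on Fourier decay \cite{Lec}. The reduction of mixing to transfer operators is that of \cite{Po85,D98a}.

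We proceed as follows. In \S\ref{s2} and \S\ref{s3} we collect the facts that we need on Anosov flows and on transfer operators. The results stated above are proved in \S\ref{s4}, except for one oscillatory estimate, which is verified in \S\ref{s5}. Examples and remaining questions are discussed in \S\ref{s6}. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Preliminaries I: Anosov flows and the canonical form}\label{s2}

Let $M$ be a closed connected Riemannian manifold of dimension $d+1$. Let $X$ be a $C^1$ Anosov field with flow $\varphi^t$ and splitting $TM=E^s\oplus\R X\oplus E^u$; see \cite{FH19} for the general theory. The \emph{canonical form} $\alpha$ is defined by $\alpha(X)=1$ and $\alpha=0$ on $E^s\oplus E^u$. It is continuous and invariant.

\begin{definition}\label{Def.theta}
A number $\theta\in(0,1]$ is \emph{admissible} if, for all $x\in M$ and $t\ge0$,
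\begin{equation}\label{2.bunch}
\|D\varphi^t|_{E^s_x}\|\,\|D_x\varphi^t\|^\theta+\|D\varphi^{-t}|_{E^u_x}\|\,\|D_x\varphi^{-t}\|^\theta\le Ce^{-ct}.
\end{equation}
The \emph{bunching exponent} $\theta(X)$ is the supremum of the admissible numbers.
\end{definition}

We have $\theta(X)>0$, and all $\theta\in(0,\theta(X))$ are admissible. By submultiplicativity, \eqref{2.bunch} holds as soon as both products are less than $1$ for one $t>0$ and all $x$. Hence $\theta(X)$ is lower semicontinuous in the $C^1$-topology. The norms in \eqref{2.bunch} are comparable to those of the induced cocycle on $TM/\R X$, which a time change only reparametrizes. Therefore $\theta(\rho X)=\theta(X)$.

The next lemma is classical, see \cite{H94}. We include the short proof.

\begin{lemma}\label{Lem.holder}
If $X$ is smooth and $\theta$ is admissible, then $\alpha$ is $\theta$-H\"older.
\end{lemma}

\begin{proof}
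Let $f=\varphi^t$ with $t$ large. For nearby points $x,y$ and $v\in T_xM$, let $v'$ be the parallel transport of $v$ to $y$, and put
$$
D(x,y):=\sup\{|\alpha_y(v')|:\ v\in E^s_x,\ |v|=1\}.
$$
Since $D_yf\,v'=(D_xf\,v)'+O(d(x,y))$ and $\alpha$ is invariant,
$$
D(x,y)\le\|Df|_{E^s_x}\|\,D(fx,fy)+Cd(x,y).
$$
By \eqref{2.bunch}, there are $d_0>0$ and $\gamma<1$ such that $\|Df|_{E^s_x}\|\le\gamma$ and $\|Df|_{E^s_x}\|\,d(fx,fy)^\theta\le\gamma\,d(x,y)^\theta$ whenever $d(x,y)\le d_0$. For $\eta>0$, let $S_\eta<\infty$ be the supremum of $D(x,y)/(d(x,y)^\theta+\eta)$ over all nearby pairs. Considering separately $d(x,y)\le d_0$ and $d(x,y)>d_0$, we get $S_\eta\le\gamma S_\eta+C$. Letting $\eta\to0$, we obtain $\alpha_y(v')-\alpha_x(v)=O(d(x,y)^\theta)$ for unit vectors $v\in E^s_x$. The same argument for $f^{-1}$ covers $v\in E^u_x$, and the case $v=X(x)$ is obvious.
\end{proof}

We will use three standard facts about transitive Anosov flows.
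\begin{itemize}
\item[(F1)] For large $T$, we have $ce^{hT}/T\le\pi(T)\le Ce^{hT}/T$, see \cite{B72}.
\item[(F2)] If two closed orbits have incommensurable periods, the flow is topologically mixing \cite{Pl72}, and its Gibbs measures are mixing \cite{Ra74}.
\item[(F3)] Let $X_j\to X$ in $C^1$. By structural stability, the closed orbits of $X_j$ and $X$ are in bijection for large $j$, and the ratios of the periods tend to $1$ uniformly. In particular, the entropies converge. If $X_j\to X$ in $C^r$ with $r>1$, the SRB measures converge weakly.
\end{itemize}
The last claim holds because structural stability turns the SRB measures into equilibrium states of uniformly convergent potentials for one flow, and the limit potential has a unique equilibrium state. Recall also that a time change transforms the SRB measure by the rule $m\mapsto m_\rho$.

\begin{lemma}\label{Lem.ubp}
If $\Cor_t(f,g)$ decays exponentially for each pair $f,g\in C^\infty(M)$, at a rate that may depend on the pair, then $N_k(t)\le Ce^{-ct}$ for some $k$.
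\end{lemma}

\begin{proof}
The closed sets $\{(f,g):|\Cor_t(f,g)|\le ne^{-t/n}\ \forall t\ge0\}$ cover the Fr\'echet space $C^\infty\times C^\infty$. One of them has an interior point $(f_0,g_0)$. By sesquilinearity, $\Cor_t(f,g)$ is a signed sum of the values of $\Cor_t$ at the four pairs $(f_0+if,g_0+jg)$, $i,j\in\{0,1\}$. This bounds it uniformly for $f,g$ in a $C^k$-ball.
\end{proof}

\section{Preliminaries II: Roof functions and transfer operators}\label{s3}

The flow of $\rho X_A$ is the special flow over $A:\T^d\to\T^d$ with roof function
$$
\tau(z)=\int_0^1\rho(z,t)^{-1}\,dt,
$$
and $\tau\in C^r$ if $\rho\in C^r$. The measure $m_\rho$ corresponds to the Lebesgue measure. If $\tau$ is cohomologous to a constant, this flow is not mixing.

Fix a Markov partition for $A$. It identifies $(\T^d,A,dz)$, up to null sets, with a mixing subshift of finite type $(\Sigma,\sigma)$ carrying its measure of maximal entropy. For $\beta\in(0,1)$, let $|v|_\beta$ be the least constant such that $|v(\omega)-v(\omega')|\le|v|_\beta\beta^k$ whenever $\omega_j=\omega_j'$ for $|j|<k$, and let $\|v\|_\beta=\|v\|_\infty+|v|_\beta$. For a suitable $\beta$, we can write
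\begin{equation}\label{3.sinai}
\tau=\tau^++u-u\circ\sigma,\qquad\|\tau^+\|_\beta+\|u\|_\beta<\infty,
\end{equation}
where $\tau^+$ is a function on the one-sided shift $\Sigma^+$, see \cite{B75,PP90}.

Let $\LL$ be the normalized transfer operator on $\Sigma^+$, and put $\LL_sv:=\LL(e^{-s\tau^+}v)$ for $s=a+ib$. For $|a|\le1\le|b|$ we have the standard estimates \cite{PP90}
\begin{gather}
\|\LL_s^nv\|_\infty\le e^{C|a|n}\|v\|_\infty,\qquad
|\LL_s^nv|_\beta\le Ce^{C|a|n}\big(|b|\,\|v\|_\infty+\beta^n|v|_\beta\big),\label{3.LY}\\
\|\LL^nv\|_\infty\le\|v\|_{L^1}+Ce^{-cn}\|v\|_\beta.\label{3.mix}
\end{gather}
It is convenient to use the norm $\|v\|_{(b)}:=\|v\|_\infty+|v|_\beta/|b|$.

\begin{proposition}[\cite{Po85,D98a}]\label{Prop.crit}
Suppose that there are $a_0,b_0>0$ such that
\begin{equation}\label{3.dol}
\|\LL_{a+ib}^n\|_\beta\le C|b|^Ce^{-cn},\qquad|a|\le a_0,\quad|b|\ge b_0,\quad n\ge0.
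\end{equation}
Then the special flow is exponentially mixing.
\end{proposition}

Indeed, \eqref{3.dol} excludes eigenfunctions of the flow and continues the Laplace transform of the correlations to a strip with polynomial bounds. This gives the decay for observables that are smooth along the orbits, and H\"older observables follow by approximation.

We also need to know that functions on $\Sigma$, viewed on $\T^d$, are almost invariant under small translations.

\begin{lemma}\label{Lem.shift}
For $e\in\R^d$ and $f$ defined on $\Sigma$,
$$
\|f(\cdot+e)-f\|_{L^1}\le C\|f\|_\beta|e|^c.
$$
If $e$ lies in the stable subspace of $A$ and $w$ is bounded and measurable on $\Sigma^+$, then $\|w(\cdot+e)-w\|_{L^1}\le C\|w\|_\infty|e|^c$.
\end{lemma}

\begin{proof}
The boundary of the partition is a union of two closed nowhere dense sets, one forward and one backward invariant. A point that is $\ell$-close to either of them avoids a fixed ball for $c\log(1/\ell)$ consecutive iterates. So the $\ell$-neighbourhood of the boundary has measure at most $C\ell^c$. Hence the $j$th symbols of $z$ and $z+e$ differ on a set of measure at most $C|A^je|^c$. For the first claim, sum over $|j|\le c'\log(1/|e|)$ with $c'$ small. For the second, sum over $j\ge0$.
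\end{proof}

\section{Main results}\label{s4}

We begin below the threshold. The following construction is the heart of Theorem \ref{Th.neg}. It uses hyperbolicity only through the existence of $\alpha$.

\begin{proposition}\label{Prop.wave}
Let $X$ be a smooth field on $M$ with an invariant $\theta$-H\"older form $\alpha$ such that $\alpha(X)=1$, where $0<\theta\le1$. Let
\begin{equation}\label{4.par}
1\le r<1+\theta,\qquad0<\kappa<\frac{1+\theta-r}{1+r},\qquad b:=\delta^{-1-\theta},\qquad\eps:=\delta^\kappa.
\end{equation}
For every small $\delta>0$ and every Borel probability measure $m$, there are smooth functions $\Psi:M\to\mathbb C$ and $\rho:M\to(0,\infty)$ such that:
\par
1) $|X\Psi-ib\Psi|\le C$ and $\|\Psi\|_{C^k}\le C_kb^k$ for all $k$;
\par
2) $m\{|\Psi|<3\eps\}\le9\eps^2$;
\par
3) on the set $\{|\Psi|\ge2\eps\}$ we have $\rho X(\arg\Psi)=b$;
\par
4) $\|\rho-1\|_{C^0}\le C/(b\eps)$, and $\|\rho-1\|_{C^r}\le C\delta^{1+\theta-r-\kappa(1+r)}\to0$.
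\par
The constants do not depend on $\delta$ or $m$.
\end{proposition}

\begin{proof}
\emph{Step 1. Local time functions.} Cover $M$ by finitely many flow boxes $U_l$ with coordinates $(y,t)$, $y\in\R^d$, in which $X=\partial_t$. Choose $\chi_l\in C_c^\infty(U_l)$ so that at each point one of them equals $1$. Since $\alpha$ is invariant, in $U_l$ it has the form $dt+a_l(y)\cdot dy$, with $a_l$ being $\theta$-H\"older.

Fix $\psi\in C_c^\infty((-1,1)^d)$ equal to $1$ on $[-\frac12,\frac12]^d$. For $j=(l,q)$ with $q\in\delta\Z^d$, put
$$
\chi_j:=\chi_l(y,t)\,\psi\Big(\frac{y-q}\delta\Big),\qquad t_j:=t+a_l(q)\cdot(y-q),
$$
keeping only those $j$ for which $\chi_j\not\equiv0$. Each point lies in at most $C$ of the supports, and at least one $\chi_j$ equals $1$ there. The $k$th derivatives of $\chi_j$ \emph{and of $X\chi_j$} are $O(\delta^{-k})$, because $X$ does not act on the factor $\psi$. The functions $t_j$ have uniformly bounded derivatives, and
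\begin{equation}\label{4.jet}
Xt_j=1,\qquad|dt_j-\alpha|\le C\delta^\theta\quad\text{on }\operatorname{supp}\chi_j.
\end{equation}

\emph{Step 2. The superposition.} For complex numbers $\omega_j$ in the unit disc, let
$$
\Psi:=\sum_j\omega_j\chi_je^{ibt_j},\qquad R:=X\Psi-ib\Psi=\sum_j\omega_j(X\chi_j)e^{ibt_j}.
$$
Assertion 1) is clear. Now take the $\omega_j$ independent and uniformly distributed in the disc. Given $x$, pick $j$ with $\chi_j(x)=1$ and condition on all other coefficients. This shows that $|\Psi(x)|<3\eps$ with probability at most $9\eps^2$. By Fubini's theorem, 2) holds for some choice of the coefficients, which we fix.

\emph{Step 3. The time change.} Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$
H(w):=\frac{\zeta(|w|/\eps)}w,\qquad Q:=\operatorname{Im}\big(R\,H(\Psi)\big),\qquad\rho:=(1+Q/b)^{-1}.
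$$
Where $|\Psi|\ge2\eps$, we have $X(\arg\Psi)=b+\operatorname{Im}(R/\Psi)=b+Q$. This gives 3).

To estimate $Q$ at a point $x$, choose $j_0$ with $x\in\operatorname{supp}\chi_{j_0}$, and set $\tilde\Psi=e^{-ibt_{j_0}}\Psi$ and $\tilde R=e^{-ibt_{j_0}}R$. Then $Q=\operatorname{Im}(\tilde RH(\tilde\Psi))$ near $x$. If $x\in\operatorname{supp}\chi_j$, then by \eqref{4.jet} the first derivatives of $b(t_j-t_{j_0})$ at $x$ are $O(b\delta^\theta)=O(\delta^{-1})$. Its second derivatives are $O(b)=O(\delta^{-2})$. So the $k$th derivatives of $\tilde\Psi$ and $\tilde R$ at $x$ are $O(\delta^{-k})$ for $k\le2$. Since $|D^kH|\le C\eps^{-1-k}$, we get
$$
\|Q\|_{C^k}\le C\eps^{-1}(\eps\delta)^{-k},\qquad k=0,1,2.
$$
As $b\eps\to\infty$, the function $\rho$ is well defined, and $\|\rho-1\|_{C^k}\le C(b\eps)^{-1}(\eps\delta)^{-k}$ for $k\le2$. Interpolation yields 4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.neg}]
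Fix $\theta\in(r-1,\theta(X))$ and $\kappa$ as in \eqref{4.par}. Note that $\kappa<1/2$, and put $p:=7/\kappa$. In the Baire space of positive functions $\rho\in c^r(M)$, consider the sets
\begin{align*}
\mathcal F_{k,n}&:=\{\rho:\ N_k(t)\le nt^{-pk}\ \text{ for all }t>n\},\\
\mathcal G_n&:=\{\rho:\ |\pi(T)-\li(e^{hT})|\le nT^{-p}e^{hT}\ \text{ for all }T>n\},
\end{align*}
where all quantities refer to $\rho X$ and $m_\rho$.

The sets $\mathcal F_{k,n}$ are closed, since each correlation depends continuously on $\rho$. If $\rho_j\to\rho$, then by (F3) the entropies converge, and for every $\eta>0$ and large $j$,
$$
\pi_{\rho_j}((1-\eta)T)\le\pi_\rho(T)\le\pi_{\rho_j}((1+\eta)T).
$$
So the sets $\mathcal G_n$ are closed too.

We claim that all these sets have empty interior. Smooth functions $\rho_0$ are dense, and $\theta(\rho_0X)=\theta(X)$. Replacing $X$ by $\rho_0X$, it therefore suffices to show that $\rho\equiv1$ is not an interior point. By Lemma \ref{Lem.holder}, Proposition \ref{Prop.wave} is available. In both steps below, $Y:=\rho X$ with $\rho$ taken from that proposition, and $c_0>0$ is a small constant independent of $\delta$.

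\emph{Step 1. Correlations.} Apply Proposition \ref{Prop.wave} to the measure $m$, and let
$$
G(w):=\zeta(|w|/\eps)\frac w{|w|},\qquad g:=G(\Psi).
$$
Then $\|g\|_{C^k}\le C_k(b/\eps)^k\le C_k\delta^{-3k}$ and $\int|g|^2dm_\rho\ge1-C\eps^2$. Since $G$ commutes with rotations,
$$
Yg-ibg=ib(\rho-1)g+\rho\,DG(\Psi)(X\Psi-ib\Psi).
$$
This function is $O(1/\eps)$ everywhere, and it vanishes where $|\Psi|>2\eps$ by assertion 3). By assertion 2),
$$
\|Yg-ibg\|_{L^1(m_\rho)}\le C\eps.
$$
As $m_\rho$ is invariant under the flow $\varphi_Y^t$ of $Y$, it follows that
$$
\Big|\int g\,dm_\rho\Big|\le C\eps/b,\qquad\|g\circ\varphi_Y^t-e^{ibt}g\|_{L^1(m_\rho)}\le C\eps t.
$$
Hence $|\Cor_t(g,g)|\ge1/2$ for $t=c_0/\eps$, and
$$
N_k(t)\ge c_k\delta^{6k}\ge c_k't^{-6k/\kappa}.
$$
For small $\delta$ this means that $\rho\notin\mathcal F_{k,n}$, while $\rho\to1$ in $C^r$.

\emph{Step 2. Closed orbits.} Let $T:=c_0/\eps$, and let $\pi$ and $h$ refer to $X$. This time apply Proposition \ref{Prop.wave} to the normalized time measure on the union of the closed orbits of period at most $T$. The total length of these orbits is at most $T\pi(T)$.

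By assertion 1), $|\Psi|$ changes with bounded speed along the orbits. So an orbit that meets $\{|\Psi|<2\eps\}$ spends time at least $c\eps$ in $\{|\Psi|<3\eps\}$. By assertion 2), the number of such orbits is at most
$$
\frac{9\eps^2\,T\pi(T)}{c\eps}\le\frac{\pi(T)}2,
$$
if $c_0$ is small. On each remaining orbit, $\arg\Psi$ turns with constant speed $b$ under the flow of $Y$. Therefore \emph{its $Y$-period lies in $\frac{2\pi}b\Z$}.

Since $T/(b\eps)\to0$, assertion 4) shows that passing from $X$ to $Y$ changes each period up to $T+2$ by less than $1$. It also gives $h_YT\le hT+1$. By the pigeonhole principle and (F1), some number $L\le T+1$ is the $Y$-period of at least
$$
\frac{c\,\pi(T)}{bT}\ge ce^{hT}T^{-3/\kappa}
$$
primitive orbits. As $\pi_Y(L)\le\pi(L+1)\le Ce^{hL}$, we have $L\ge T/2$ for small $\delta$. Thus $\pi_Y$ jumps at $L$ by at least $ce^{h_YL}L^{-3/\kappa}$. The function $\li$ is continuous, so $\rho\notin\mathcal G_n$ for small $\delta$.

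This proves the claim, and so both upper limits are infinite for generic $\rho$. The statement about a pair of smooth observables follows from Lemma \ref{Lem.ubp}. Finally, fix two closed orbits. For each rational number, the condition that it equals the ratio of their periods defines a closed nowhere dense set of $\rho$. By (F2), a generic time change is topologically mixing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.fields}]
The set $\mathcal A^r$ is a union of countably many open sets $\{\theta(X)>\theta\}$ with $\theta>r-1$. On each of them, define $\mathcal G_n$ and, if $r>1$, $\mathcal F_{k,n}$ as above, using the SRB measure. These sets are closed by (F3). Smooth fields are dense, and Steps 1 and 2 show that none of them is an interior point. It remains to apply Baire's theorem and Lemma \ref{Lem.ubp}.
\end{proof}

We now pass above the threshold. Let $E^u$ and $E^s$ denote the unstable and stable subspaces of $A$. For functions on $\T^d$, put
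$$
\omega^u(v):=\sup_{x\in E^u,\,|x|\le1}\|v(\cdot+x)-v\|_{L^1},\qquad
\omega^s(w):=\sup_{y\in E^s,\,|y|\le1}\|w(\cdot+y)-w\|_{L^1}.
$$
We also write $\tau_j:=\tau\circ A^j$ and $\Phi_n:=\sum_{|j|\le n}\tau_j$.

\begin{proposition}\label{Prop.osc}
Let $A$ be as in Theorem \ref{Th.main}. Let $\tau\in C^r(\T^d)$, $r>1+\theta(A)$, be not cohomologous to a constant. Then, for $|b|\ge C$, $n\ge C\log|b|$ and all measurable $v,w$ with $|v|,|w|\le1$,
\begin{equation}\label{4.osc}
\Big|\int_{\T^d}v\,w\,e^{ib\Phi_n}\,dz\Big|\le C|b|^{-c}+2\,\omega^u(v)^{1/2}+2\,\omega^s(w)^{1/2}.
\end{equation}
\end{proposition}

The proof is postponed to \S\ref{s5}.

\begin{proof}[Proof of Theorem \ref{Th.main}]
Part 2) follows from Theorem \ref{Th.neg} and its last argument, together with (F2).

For part 1), note that $\tau$ is cohomologous to a constant if and only if all its periodic averages agree, by the Liv\v sic theorem. This condition defines a closed nowhere dense set of $\rho$, and on this set the flow is not mixing. So we assume that it fails, and we verify \eqref{3.dol}.

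\emph{Step 1. An $L^1$-estimate.} Let $\|v\|_{(b)}\le1$, and let $w$ be a measurable function on $\Sigma^+$ with $|w|\le1$. By duality and \eqref{3.sinai},
$$
\int w\,\LL_{ib}^{2n+1}v=\int_{\T^d}V\,W\,e^{-ib\Phi_n}\,dz,
$$
where $V:=(ve^{ibu})\circ A^{-n}$ and $W:=(we^{-ibu})\circ A^{n+1}$. The norms $\|ve^{ibu}\|_\beta$ and $\|e^{-ibu}\|_\beta$ are $O(|b|)$. The map $A^{-n}$ contracts $E^u$, and $A^{n+1}$ contracts $E^s$. So Lemma \ref{Lem.shift} gives $\omega^u(V)+\omega^s(W)\le C|b|e^{-cn}$. By Proposition \ref{Prop.osc}, if $C_1$ is large,
$$
\|\LL_{ib}^{2n+1}v\|_{L^1}\le C|b|^{-c},\qquad n\ge C_1\log|b|.
$$

\emph{Step 2. The imaginary axis.} Increase $C_1$ if necessary. Applying \eqref{3.mix} to the function $|\LL_{ib}^{2n+1}v|$, whose $\|\cdot\|_\beta$-norm is $O(|b|)$, we get $\|\LL_{ib}^{3n+1}v\|_\infty\le C|b|^{-c}$. Another $n$ iterates and \eqref{3.LY} give
\begin{equation}\label{4.axis}
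\|\LL_{ib}^{4n+1}\|_{(b)}\le C|b|^{-c},\qquad n\ge C_1\log|b|.
\end{equation}

\emph{Step 3. A strip.} Fix a large $|b|$, and let $N:=4\lceil2C_1\log|b|\rceil+1$. The function $s\mapsto\log\|\LL_s^N\|_{(b)}$ is subharmonic in the disc $|s-ib|\le1$. It is at most $C\log|b|$ there by \eqref{3.LY}, and at most $-c\log|b|$ on the vertical diameter by \eqref{4.axis}. In either half-disc, the harmonic measure of this diameter, seen from $a+ib$, tends to $1$ as $a\to0$. Hence there is $a_0>0$, independent of $b$, such that
$$
\|\LL_{a+ib}^N\|_{(b)}\le|b|^{-c/2},\qquad|a|\le a_0.
$$
Write an arbitrary $n$ as $qN+n'$ with $0\le n'<N$, and use \eqref{3.LY} for the last $n'$ iterates. Since $N\le C\log|b|$, we obtain \eqref{3.dol}. Proposition \ref{Prop.crit} finishes the proof, up to the verification of Proposition \ref{Prop.osc}.
\end{proof}

\section{Verifying the oscillatory estimate}\label{s5}

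Proposition \ref{Prop.osc} does not change if we replace $A$ by $A^{-1}$ and exchange $v$ and $w$. So we may assume that the minimum in \eqref{1.theta} is attained by the first term. With $\theta=\theta(A)$, $\mu=\mu_-$ and $\lambda=\lambda_-$, this means
\begin{equation}\label{5.scale}
\mu\lambda^\theta=1.
\end{equation}
Decreasing $r$, we may also assume that $1+\theta<r<2$ if $\theta<1$, and that $2<r<3$ if $\theta=1$. In both cases $\mu\lambda^{r-1}<1$.

Choose invariant subspaces $E\subset E^u$ and $F\subset E^s$, of dimension one or two, with Euclidean norms for which
$$
|Ax|=\mu|x|\quad(x\in E),\qquad|Ay|=\lambda|y|\quad(y\in F).
$$
No nonzero integer covector vanishes on $E$, since the rational covectors vanishing on $E$ form a proper invariant subspace, which is trivial by irreducibility. The same holds for $F$. In particular, $F$ acts minimally on $\T^d$ by translations.

Write $\partial_ef:=f(\cdot+e)-f$, and let $d_Ef$ be the restriction of $df$ to $E$. For $y_1,y_2\in F$, define
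$$
K_j(z;y_1,y_2):=\partial_{y_1}\partial_{y_2}d_E\tau_j(z)\in E^*,\qquad K:=\sum_{j\in\Z}K_j.
$$
Since $d\tau\in C^{r-1}$ and $0<r-1<2$, for $|y_1|,|y_2|\le\ell$ we have
\begin{equation}\label{5.term}
|K_j(z;y_1,y_2)|\le C\mu^j\min\{1,(\lambda^j\ell)^{r-1}\}.
\end{equation}
So the series converges locally uniformly. Splitting it where $\lambda^j\ell\approx1$ and using \eqref{5.scale}, we get
\begin{equation}\label{5.upper}
|K(z;y_1,y_2)|\le C\ell^\theta.
\end{equation}
Shifting the index gives the scaling relation
\begin{equation}\label{5.self}
|K(z;y_1,y_2)|=\mu\,|K(Az;Ay_1,Ay_2)|.
\end{equation}
Finally, a term by term computation shows that
\begin{equation}\label{5.mixed}
\sum_{i,j\in\{0,1\}}(-1)^{i+j}K(z;y_1+ie_1,y_2+je_2)=K(z+y_1+y_2;e_1,e_2).
\end{equation}

We first show that \eqref{5.upper} is sharp at every point and at every scale.

\begin{lemma}\label{Lem.lower}
For all $z\in\T^d$ and $0<\ell\le2$,
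$$
M(z,\ell):=\max_{|y_1|,|y_2|\le\ell}|K(z;y_1,y_2)|\ge c\,\ell^\theta.
$$
\end{lemma}

\begin{proof}
Suppose that $K\equiv0$. The Fourier coefficient of $K(\cdot\,;y_1,y_2)$ at $\xi\in\Z^d\setminus\{0\}$ equals
$$
2\pi i\,(e^{2\pi i\xi\cdot y_1}-1)(e^{2\pi i\xi\cdot y_2}-1)\Big(\sum_j\hat\tau_j(\xi)\Big)\,\xi|_E.
$$
As $\xi$ vanishes neither on $E$ nor on $F$, we get $\sum_j\hat\tau_j(\xi)=0$. Put $\tau'=\tau-\int\tau$. The functional $g\mapsto\sum_j\int(\tau'\circ A^j)\,g$ then vanishes on trigonometric polynomials. It is continuous in the $C^{1/2}$-norm, because $A$ has exponential decay of correlations. Hence it vanishes at $g=\tau'$, that is, $\tau'$ has zero asymptotic variance. By \cite[Proposition 4.12]{PP90} and the Liv\v sic theorem, $\tau'$ is a coboundary, contrary to the assumption.

Thus $|K(\cdot\,;e_1,e_2)|\ge c$ on some nonempty open set $U$, for some $e_1,e_2\in F$. By minimality and compactness, for every $z$ there is $y\in F$ with $|y|\le C$ and $z+y\in U$. Formula \eqref{5.mixed} with $(y_1,y_2)=(y,0)$ gives $M(z,\ell_0)\ge c/4$ for all $z$ and a fixed $\ell_0\ge2$. By \eqref{5.self} and \eqref{5.scale},
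$$
M(z,\lambda^N\ell_0)=\lambda^{N\theta}M(A^{-N}z,\ell_0),\qquad N\ge0,
$$
and the lemma follows since $M$ is monotone in $\ell$.
\end{proof}

The next lemma turns this into a bound for sublevel sets. Some care is needed, because for $\theta=1$ the function $K$ need not be Lipschitz.

\begin{lemma}\label{Lem.sub}
Let $\delta=\lambda^N$, $N\ge0$. For all $z\in\T^d$ and $t>0$, the set
$$
\{(y_1,y_2):\ |y_1|,|y_2|\le2\delta,\ \ |K(z;y_1,y_2)|\le t\delta^\theta\}
$$
has measure at most $Ct^c\delta^{2\dim F}$.
\end{lemma}

\begin{proof}
By \eqref{5.self}, we may take $\delta=1$. Identify $F\times F$ with $\R^D$ by an orthonormal basis in each factor, and put $f:=K(z;\cdot,\cdot)$. Let $P$ be a coordinate cube of side $\ell\le4$, and let $M_P:=\max_P|f|$. Applying \eqref{5.mixed} at the centre of $P$ and Lemma \ref{Lem.lower}, we get
\begin{equation}\label{5.cube}
M_P\ge c\,\ell^\theta.
\end{equation}
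For $e=(e_1,e_2)$, the second difference $\partial_e^2f(y_1,y_2)$ equals
$$
K(z+y_1+y_2;e_1+e_2,e_1+e_2)-K(z+y_1;e_1,e_1)-K(z+y_2;e_2,e_2).
$$
So $|\partial_e^2f|\le C|e|^\theta$ by \eqref{5.upper}.

Let $|f|$ attain its maximum over $P$ at $q$, and let $e\in2^{-J}(P-q)$. Iterating the identity $\partial_{2e}=2\partial_e+\partial_e^2$, as in Marchaud's inequality, we obtain
$$
|\partial_ef(q)|\le2^{-J}|\partial_{2^Je}f(q)|+\sum_{i<J}2^{-i-1}|\partial_{2^ie}^2f(q)|
\le2^{1-J}M_P+CJ2^{-J\theta}\ell^\theta.
$$
By \eqref{5.cube}, the right-hand side is at most $M_P/2$ for a large $J$ that does not depend on $z$ or $P$. Therefore $|f|\ge c\ell^\theta/2$ on the cube $q+2^{-J}(P-q)$. If $P$ is divided into equal cubes of side $2^{-J-1}\ell$, this smaller cube contains at least one of them.

Start with $[-2,2]^D$, remove one such subcube, and repeat the procedure in each of the remaining ones. After $i$ steps, we see that the set where $|f|<c\,2^{-(J+1)i\theta}$ has measure at most $4^D(1-2^{-(J+1)D})^i$. This is the required power bound.
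\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Proposition \ref{Prop.osc}]
Put $\eta:=(r-1-\theta)/2>0$, and choose $\delta=\lambda^N$ so that $|b|$ is comparable to $\delta^{-1-\theta-\eta}$. Let $x'$ and $y'$ be uniformly distributed in the $\delta$-balls of $E$ and $F$. Let $x\in E$ and $y_1,y_2\in F$ be independent random vectors, each distributed as the difference of two independent copies of $x'$ or $y'$, respectively. We abbreviate $\Phi=\Phi_n$.

\emph{Step 1. Differencing.} Denote the integral in \eqref{4.osc} by $I$. Translate its variable by $x'$, replace $v(z+x')$ by $v(z)$, average over $x'$, and apply the Cauchy--Schwarz inequality. This gives
$$
|I|\le\omega^u(v)+\big(\E_x|I_x|\big)^{1/2},\qquad I_x:=\int w(z+x)\,\overline{w(z)}\,e^{ib\,\partial_x\Phi}\,dz.
$$
The same operation with $y'$ removes the factors $w$:
$$
|I_x|\le2\omega^s(w)+\big(\E_{y_1}|I_{x,y_1}|\big)^{1/2},\qquad I_{x,y_1}:=\int e^{ib\,\partial_{y_1}\partial_x\Phi}\,dz.
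$$
A third application gives $|I_{x,y_1}|^2\le\E_{y_2}\int e^{ib\,\partial_{y_2}\partial_{y_1}\partial_x\Phi}\,dz$. By Jensen's inequality,
\begin{equation}\label{5.weyl}
|I|\le\omega^u(v)+(2\omega^s(w))^{1/2}+S^{1/8},\qquad
S:=\E\int e^{ib\,\partial_{y_1}\partial_{y_2}\partial_x\Phi}\,dz.
\end{equation}

\emph{Step 2. The phase is almost linear in $x$.} We claim that
\begin{equation}\label{5.lin}
\partial_{y_1}\partial_{y_2}\partial_x\Phi(z)=K(z;y_1,y_2)\,x+O(\delta^r).
\end{equation}
Indeed,
$$
D_j:=\partial_{y_1}\partial_{y_2}\partial_x\tau_j(z)=\int_0^1K_j(z+tx;y_1,y_2)\,x\,dt.
$$
Put $L_j:=K_j(z;y_1,y_2)\,x$. For $j>0$, estimate \eqref{5.term} gives
$$
|D_j|+|L_j|\le C\delta^r(\mu\lambda^{r-1})^j,
$$
which is summable. For $j\le0$, we use the regularity of $d\tau$ in the direction of $x$:
$$
|D_j-L_j|\le
\begin{cases}
C(\mu^j\delta)^r,&\theta<1,\ r<2,\\[1mm]
C(\mu^j\delta)^2(\lambda^j\delta)^{r-2}=C\mu^{(4-r)j}\delta^r,&\theta=1,\ 2<r<3.
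\end{cases}
$$
Both bounds sum to $O(\delta^r)$. Finally, $\sum_{j<-n}|L_j|\le C\delta\mu^{-n}\le C\delta^r$, since $n\ge C\log|b|$. This proves \eqref{5.lin}.

\emph{Step 3. Averaging over $x$.} We have $|b|\delta^r\le C\delta^\eta$. The decay of the Fourier transform of a ball gives $|\E_xe^{ibKx}|\le C/(|b|\,\delta\,|K|)$, which is at most $C\delta^{\eta/2}$ if $|K|\ge\delta^{\theta+\eta/2}$. The density of $(y_1,y_2)$ is $O(\delta^{-2\dim F})$. So, by Lemma \ref{Lem.sub}, the event $|K|<\delta^{\theta+\eta/2}$ has probability at most $C\delta^{c\eta/2}$ for every $z$. Altogether,
$$
S\le C\big(\delta^\eta+\delta^{\eta/2}+\delta^{c\eta/2}\big)\le C|b|^{-c}.
$$
Since $\omega^u(v)\le2$, inequality \eqref{5.weyl} now implies \eqref{4.osc}. This proves the proposition and completes the proof of Theorem \ref{Th.main}.
\end{proof}

\section{Examples and concluding remarks}\label{s6}

\begin{example}
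Every hyperbolic matrix in $GL_2(\Z)$ is irreducible and has $\theta(A)=1$. So for the suspension of the cat map the critical regularity is exactly $2$. Every mixing $C^{2+\eps}$ time change mixes exponentially with respect to its invariant volume, while a generic $c^{2-\eps}$ time change does not. For this family, the first statement lowers the smoothness required in \cite{T18}.
\end{example}

\begin{example}
Every hyperbolic matrix in $GL_3(\Z)$ is irreducible as well. Passing to the inverse if necessary, assume that it has two expanding eigenvalues. Then
$$
r_*=1+\frac{\log\mu_-}{\log\mu_-+\log\mu_+}\le\frac32,
$$
with equality when these eigenvalues are complex. In the case of equality, the stable holonomies are $C^{1+\eps}$ for $r>3/2$, and part 1) of Theorem \ref{Th.main} can also be deduced from \cite{MV23}. If $\mu_-<\mu_+$, that route requires $\mu_+$ in the numerator and does not reach the threshold.
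\end{example}

\begin{example}
We have $\theta(X)=1$ for every smooth volume-preserving Anosov flow in dimension three, and for the geodesic flow of every closed hyperbolic manifold. By Theorem \ref{Th.neg}, none of these flows is stably exponentially mixing in the $C^r$-topology for any $r<2$. Each is a $C^r$-limit of its own time changes which are mixing, preserve a $C^r$ volume, and do not mix exponentially. In particular, the theorems of \cite{T18,TZ23} do not extend to $r<2$.
\end{example}

\begin{remark}
Steps 1 and 2 in the proof of Theorem \ref{Th.neg} work for every $r<1+\theta(X)$, so Baire's theorem can also be applied in the Fr\'echet space $\bigcap_{r<1+\theta(X)}C^r$. Thus a single time change, belonging to all these classes, fails to mix exponentially. On the other hand, the density of smooth functions is essential in our argument. We make no claim about generic elements of the nonseparable space $C^r$ for noninteger $r<1+\theta(X)$.
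\end{remark}

\begin{remark}
Two questions are not settled here. The first is the endpoint $r=r_*$ in Theorem \ref{Th.main}. The second is whether the range $r<1+\theta(X)$ in Theorem \ref{Th.neg} is optimal beyond the toral suspensions, for instance for geodesic flows of hyperbolic surfaces. The argument of \S\ref{s5} uses that the translations along $E$ and $F$ commute and preserve the measure, and some substitute for this would be needed.
\end{remark}

\end{document}
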